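\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\AI}{\mathrm{AI}}
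\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}

\title{\textbf{Derivatives and cubic base change for $GL(n)$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a cubic extension of number fields, not necessarily Galois. We prove, for every $n$, the existence of
base change from $GL(n)$ over $F$ to $GL(n)$ over $E$, and of automorphic induction from $GL(n)$ over $E$ to $GL(3n)$
over $F$. Both lifts agree with the local Langlands correspondence at all places. They are constructed together, by
induction on the rank, with the help of derivatives attached to the stabiliser of two hyperplanes.\\
As a consequence, the strong Artin conjecture holds for supersolvable groups of order $2^i3^j$.
\end{abstract}

\section*{Introduction}

Let $E/F$ be a finite extension of number fields. Langlands' functoriality predicts that restriction and induction of
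Galois representations have automorphic counterparts, base change and automorphic induction. Our main result
(Theorem \ref{main}) establishes both, in every rank and at every place, when $E/F$ is an arbitrary cubic extension.

For cyclic extensions this is the theorem of Arthur and Clozel \cite{AC}. Their result does not reach a non-normal cubic
field such as $\mathbb{Q}(\sqrt[3]{2})$. One can lift to the Galois closure and descend along a quadratic extension, but at
the inert places this determines only the squares of the Satake parameters. In the non-normal case Jacquet,
Piatetski-Shapiro and Shalika constructed the induction of Hecke characters \cite{JPS1}. They deduced base change for
$GL(2)$ from it \cite{JPS2}, by an argument which also applies to $GL(3)$. This lift was the key to Tunnell's theorem on
octahedral representations \cite{Tu}, and Mao and Rallis later gave another construction of it \cite{MR}. To our
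knowledge, base change for general cuspidal representations of $GL(n)$ was open for all $n\geq4$, and induction
for all $n\geq2$.

We continue the alternation begun in \cite{JPS2}. The twisted $L$-functions of a base change are controlled by automorphic
induction, and conversely, so that a converse theorem passes from each lift to the other. The converse theorem of Cogdell and
Piatetski-Shapiro \cite{CP2} needs twists of rank up to $n-2$. With it the argument is circular at once, since base change
for $GL(4)$ and induction for $GL(2)$ each require the other. With twists of rank at most $n/2$, base change in rank $n$
requires induction in rank at most $n/2$, which requires base change in rank at most $3n/4$, and the induction closes.
That such twists should suffice was conjectured in \cite[Section 8]{CP2}, and the local analogue is due to Chai \cite{Ch}
and to Jacquet and Liu \cite{JL}. We know of no published proof of the global statement, so we prove the form of it
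that we need (Theorem \ref{conv}).

Our proof has parallels with the method of \cite{M1}, which builds on \cite{BZ} and \cite{CP4}. There the mirabolic subgroup is replaced
by suitable analogues, and each derivative functor is identified with a concrete operation on Whittaker functions by
computing the kernel of that operation. Vectors are then lifted from the derivatives one step at a time. Our analogue of the
mirabolic subgroup is the common stabiliser of two hyperplanes. Its derivatives lower the rank by two, which accounts for
the bound $n/2$. The concrete operation is a global Fourier coefficient, and we compute its kernel at a finite set of places.
We also use the exchange of roots of \cite{GRS}, organised by a varying grading as in \cite{GGS}. The use of weak
approximation and of ramified twists comes from \cite{CP1} and \cite{CP5}.

Section 1 introduces the unipotent groups involved and describes the orbits of their characters.\\
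Section 2 studies the corresponding derivatives of Poincar\'e series, and ends with the converse theorem.\\
Section 3 contains the construction of the two lifts. It also gives applications to towers of fields (Corollary \ref{towers}),
to Artin representations (Corollary \ref{artin}) and to descent (Corollary \ref{descent}).

\section{Mirabolic subgroups and unipotent characters}

In Sections 1 and 2, $k$ is a number field with ad\`ele ring $\A$, and $\psi$ is a nontrivial character of $k\backslash\A$.
We fix $n\geq3$ and put
$$G=GL(n),\qquad m=[n/2],\qquad r=n-1-m.$$
Thus $r\geq1$, and $m$ is $r$ or $r+1$. The group $G$ acts on column vectors, with standard basis $e_1,\dots,e_n$. Let $N$ be
the upper triangular unipotent subgroup. It lies in two mirabolic subgroups: the group $P$ of matrices with last row
$(0,\dots,0,1)$, and the stabiliser $Q$ of $e_1$.

A \emph{nilpotent algebra} is an associative subalgebra $\fa$ of $M_n(k)$, without unit, some power of which is zero. It
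defines a unipotent $k$-group $N_\fa=1+\fa$, and we write $[N_\fa]$ for the compact space $N_\fa(k)\backslash N_\fa(\A)$.
A \emph{character} of $\fa$ is a $k$-linear form $\chi$ vanishing on $\fa^2$. It gives a character
$\psi_\chi(1+X)=\psi(\chi(X))$ of $N_\fa(\A)$, trivial on $N_\fa(k)$. An element $\gamma\in G(k)$ carries $\chi$ to the
character $(\gamma\chi)(X)=\chi(\gamma^{-1}X\gamma)$ of $\gamma\fa\gamma^{-1}$.

If $\fb^2\subset\fc\subset\fb$, then $N_\fc$ is normal in $N_\fb$, and the quotient is the vector group $\fb/\fc$. For a
character $\chi$ of $\fb$, we then denote by $\cE(\fb,\fc,\chi)$ the affine space of linear forms on $\fb$ which agree with
$\chi$ on $\fc$. All its elements are characters of $\fb$.

We rename the basis vectors as
$$a_i=e_{n-i}\quad(0\leq i\leq r),\qquad b_j=e_{m-j}\quad(0\leq j\leq m-1).$$
For basis vectors $u$ and $u'$, we write $(u\to u')$ for the matrix sending $u$ to $u'$ and the other basis vectors to $0$.
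Let $H$ be the hyperplane spanned by all basis vectors except $a_0$, and let $\ell$ be the line $ka_r=ke_{m+1}$. Define
$f\in M_n(k)$ by
$$fa_i=a_{i-1},\quad fb_j=b_{j-1}\quad(i,j\geq1),\qquad fa_0=fb_0=0.$$
For any matrix $f'$ we put $\theta_{f'}(X)=\tr(f'X)$, and we set $\theta=\theta_f$. Thus $\theta(X)=\sum_{i\neq m}X_{i,i+1}$.
We abbreviate $\cE(\fb,\fc,\theta)$ to $\cE(\fb,\fc)$. The following algebras will be used.

\begin{itemize}
\item The algebra $\fn$ of strictly upper triangular matrices, with its character $\theta_N(X)=\sum_iX_{i,i+1}$, and the
subalgebra $\fy$ of those whose first $m+1$ columns vanish.

\item For $c\in\frac12\mathbb{Z}$ with $0\leq c\leq r$, we grade $k^n$, hence also $M_n(k)$, by $\deg_ca_i=i$ and
$\deg_cb_j=j+c$. Let $\fa_c$ be the span of the matrices $(u\to u')$ of positive degree with $u\neq a_r$. This is a nilpotent
algebra, and $N_{\fa_c}$ stabilises $H$ and $\ell$. The matrix $f$ has degree $-1$, so $\theta$ vanishes in all degrees other
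than $1$. In particular $\theta$ is a character of $\fa_c$ when $c$ is an integer. For $c=r$, the algebra $\fa_r$ is spanned by $\fy$
and the $(b_j\to b_{j'})$ with $j<j'$. Hence
\begin{equation}\label{ar}
\fy\subset\fa_r\subset\fn,\qquad\theta=\theta_N\ \text{ on }\fa_r.
\end{equation}

\item Let $k^n=\cV_0\oplus\dots\oplus\cV_r$ be the grading for $c=0$. For $i<r$, the space $\cV_i$ has basis $a_i,b_i$. The
space $\cV_r$ has basis $a_r$ if $n$ is odd, and $a_r,b_r$ if $n$ is even. The algebra $\fa_0$ consists of all matrices of
positive degree. For $0\leq j\leq r$, let $\fu_j$ be the set of elements of $\fa_0$ which vanish on $\cV_{\geq j}$. Then
$\fu_0=0$, $\fu_r=\fa_0$, and for $j\geq1$
$$\fu_j=\fu_{j-1}\oplus\Hom(\cV_{j-1},\cV_{\geq j}),\qquad\fu_j^2\subset\fu_{j-1}.$$
For $t\in k$, let $H_t$ be the hyperplane spanned by $b_0+ta_0$ and $\cV_{\geq1}$, so that $H_0=H$. The group $N_{\fa_0}$
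stabilises every $H_t$. The $\fu_j$ play, for the stabiliser of two of these hyperplanes, the part played by the last columns
of $N$ for $P$.
\end{itemize}

The first lemma connects $\fa_r$ to $\fa_0$ by exchanging roots.

\begin{LM}\label{exchange}
Let $c$ be an integer with $0\leq c<r$, let $\fe=\fa_c\cap\fa_{c+1}$, and let $\fb$ be $\fa_c$ or $\fa_{c+1}$. Then
$\fb^2\subset\fe$. Moreover there is an affine map $\chi\mapsto\gamma(\chi)$ from $\cE(\fb,\fe)$ to $G(k)$, equal to $1$ at
$\theta$, such that $\gamma(\chi)$ normalises $\fb$, stabilises $H$ and $\ell$, and carries $\theta_{|\fb}$ to $\chi$.
\end{LM}
\begin{proof}
We use the grading $\deg_{c+1/2}$. The part of $\fa_{c+1/2}$ of degree at least $1$ is $\fe$, so $\fa_{c+1/2}^2\subset\fe$.
The part of degree $1/2$ is $\mathfrak{x}\oplus\mathfrak{z}$, where $\mathfrak{x}$ and $\mathfrak{z}$ have the respective bases
$$X_j=(b_j\to a_{j+c+1}),\qquad Z_j=(a_{j+c}\to b_j),\qquad0\leq j\leq r-c-1.$$
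We have $\fa_c=\fe\oplus\mathfrak{x}$ and $\fa_{c+1}=\fe\oplus\mathfrak{z}$. Therefore $\fb^2\subset\fe$, and
$N_{\fa_{c+1/2}}$ normalises $\fb$. One computes
$$\theta(Z_lX_j-X_jZ_l)=\delta_{l,j+1}-\delta_{l,j},$$
so $(X,Z)\mapsto\theta(ZX-XZ)$ is a perfect pairing between $\mathfrak{x}$ and $\mathfrak{z}$.

Take $\fb=\fa_{c+1}$ and $\gamma=1+X$ with $X\in\mathfrak{x}$. As $X^2=0$, we have
$(\gamma\theta)(Y)=\theta(Y+YX-XY-XYX)$. For reasons of degree, this is $\theta(Y)$ if $Y\in\fe$, and $\theta(YX-XY)$ if
$Y\in\mathfrak{z}$. Hence $X\mapsto(1+X)\theta$ is an affine isomorphism from $\mathfrak{x}$ onto $\cE(\fb,\fe)$, and its
inverse gives the required map. For $\fb=\fa_c$, interchange $\mathfrak{x}$ and $\mathfrak{z}$.
\end{proof}

In the rest of this section the grading is $\deg_0$. The next lemma moves $f$ and $H$ independently while $\ell$ stays fixed.

\begin{LM}\label{open}
Let $f'$ range over the matrices of degree $-1$, and $t$ over $k$. There is a rational map $(f',t)\mapsto\gamma$ with values in
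$\prod_iGL(\cV_i)$, defined and equal to $1$ at $(f,0)$, such that
$$\gamma f\gamma^{-1}=f',\qquad\gamma H=H_t,\qquad\gamma\ell=\ell.$$
\end{LM}
\begin{proof}
Let $y=b_{m-1}+xa_{m-1}$, where the scalar $x$ is determined by the condition $f'^{\,m-1}y\in H_t$. This is a linear equation
in $x$, and at $(f,0)$ it reads $x=0$. So $x$ is a rational function of $(f',t)$, defined and equal to $0$ at $(f,0)$. Put
$$\gamma a_i=f'^{\,r-i}a_r,\qquad\gamma b_j=f'^{\,m-1-j}y.$$
This matrix has degree $0$ and equals $1$ at $(f,0)$. Since $f'$ vanishes on $\cV_0$, it satisfies $\gamma f=f'\gamma$.
Finally $\gamma a_r=a_r$ and $\gamma b_0\in H_t$, which gives the other two equalities wherever $\gamma$ is invertible.
\end{proof}

The trace pairing identifies $\cE(\fu_j,\fu_{j-1})$ with the set of restrictions to $\fu_j$ of the forms $\theta_{f+\phi}$,
where $\phi\in\Hom(\cV_{\geq j},\cV_{j-1})$. For $j=r$, the matrices $f+\phi$ have degree $-1$, so Lemma \ref{open} applies to
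them. For the other values of $j$ we have the following.

\begin{LM}\label{column}
Let $1\leq j<r$. There is a rational map $\chi\mapsto\gamma(\chi)$ from $\cE(\fu_j,\fu_{j-1})$ to $G$, defined and equal to $1$
at $\theta$, such that $\gamma(\chi)$ normalises $\fu_j$, stabilises every $H_t$, and carries $\theta_{|\fu_j}$ to $\chi$.
\end{LM}
\begin{proof}
Let $\gamma\in GL(\cV_{\geq j})$ act as the identity on $\cV_{<j}$. It normalises $\fu_j$, stabilises every $H_t$, and fixes
$\theta_{|\fu_{j-1}}$. Let $\bar f:\cV_{\geq j}\to\cV_{j-1}$ be the corresponding block of $f$. On $\Hom(\cV_{j-1},\cV_{\geq j})$
we have $(\gamma\theta)(X)=\tr(\bar f\gamma^{-1}X)$. The map $\bar f$ is onto, so it has a right inverse $\sigma$. For
$\chi=\theta_{f+\phi}$, take $\gamma(\chi)=(1+\sigma\phi)^{-1}$.
\end{proof}

\section{Derivatives and twisted $L$-functions}

For any $d\geq1$, let $\cU(d,k)$ be the set of irreducible admissible representations of $GL(d,\A)$ whose local components
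are unitary and generic, and whose central character is trivial on $k^*$. These representations are not assumed to be
automorphic. If $\Pi$ is one of them and $\tau$ is cuspidal, the product over all places $L(s,\Pi\times\tau)$ converges for
$\mathrm{Re}(s)$ large. The global factor $\epsilon(s,\Pi\times\tau)$ does not depend on $\psi$. As in \cite{CP1}, we say that
$L(s,\Pi\times\tau)$ is \emph{nice} if it and $L(s,\widetilde\Pi\times\widetilde\tau)$ extend to entire functions, bounded in
vertical strips, and
$$L(s,\Pi\times\tau)=\epsilon(s,\Pi\times\tau)L(1-s,\widetilde\Pi\times\widetilde\tau).$$

Fix $\Pi\in\cU(n,k)$, and a nonempty finite set $S$ of finite places. We let $\Pi$ act on its space of smooth vectors, which at
infinity is a Fr\'echet representation of moderate growth. We write $\Pi=\Pi_S\otimes\Pi^S$ and $G(\A)=G_S\times G^S$, and we
denote by $g_S$ and $g^S$ the components of $g\in G(\A)$.

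A statement about rational points of a variety holds \emph{near} $x_0$ if it holds at all rational points of some
neighbourhood of $x_0$ for the topology of $\prod_{v\in S}k_v$. The smoothness of $\Pi_S$ will be used as follows. If
$x\mapsto\gamma(x)\in G$ is a rational map, defined and equal to $1$ at $x_0$, and if $\xi\in\Pi_S$, then $\gamma(x)_S$ fixes
$\xi$ for $x$ near $x_0$.

By a \emph{form} on $\Pi$ we mean a linear form which is continuous in the archimedean variable. We use three operations on
forms.

\begin{itemize}
\item The group $G(k)$ acts by $(\gamma\lambda)(w)=\lambda(\gamma^{-1}w)$.

\item If $\chi$ is a character of a nilpotent algebra $\fa$, and $\lambda$ is fixed by $N_\fa(k)$, we put
$$\lambda_{\fa,\chi}(w)=\int_{[N_\fa]}\lambda(uw)\psi_\chi(u)^{-1}du,$$
the total volume being $1$. This form transforms by $\psi_\chi$ under $N_\fa(\A)$. We write $\lambda_\fa$ for
$\lambda_{\fa,\theta}$.

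\item The \emph{kernel at $S$} of $\lambda$ is
$$\cK(\lambda)=\{\xi\in\Pi_S\ :\ \lambda(\xi\otimes\zeta)=0\text{ for all }\zeta\in\Pi^S\}.$$
\end{itemize}

For $\gamma\in G(k)$ we have
\begin{equation}\label{transport}
\gamma(\lambda_{\fa,\chi})=(\gamma\lambda)_{\gamma\fa\gamma^{-1},\gamma\chi},\qquad\cK(\gamma\lambda)=\gamma_S\cK(\lambda).
\end{equation}
Let $\Pi_S(\fa,\chi)$ be the span of the vectors $u\xi-\psi_\chi(u)\xi$, with $u\in N_{\fa,S}$ and $\xi\in\Pi_S$. It is contained
in $\cK(\lambda_{\fa,\chi})$, and $\Pi_S/\Pi_S(\fa,\chi)$ is a twisted Jacquet module, that is, an unnormalised derivative of
$\Pi_S$. Part c) of the next proposition lifts vectors from this derivative. It is the counterpart, for global forms, of the
description of the functor $\Phi^-$ in \cite{CP4} and \cite[Section 2]{M1}.

\begin{prop}\label{der}
Let $\fc\subset\fb$ be nilpotent algebras, $\chi$ a character of $\fb$, and $\lambda$ a form fixed by $N_\fb(k)$.
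\begin{description}
\item a) One has $\cK(\lambda_{\fc,\chi})\subset\cK(\lambda_{\fb,\chi})$.
\item b) If $\fb^2\subset\fc$, then $\cK(\lambda_{\fc,\chi})$ is the intersection of the $\cK(\lambda_{\fb,\chi'})$ for
$\chi'\in\cE(\fb,\fc,\chi)$.
\item c) Suppose that $\fb^2\subset\fc$, and that $\xi\in\cK(\lambda_{\fb,\chi'})$ for all $\chi'\in\cE(\fb,\fc,\chi)$ near $\chi$.
Then there is $\xi'\in\cK(\lambda_{\fc,\chi})$ with $\xi'-\xi\in\Pi_S(\fb,\chi)$.
\end{description}
\end{prop}
\begin{proof}
We begin with b). For $\xi\in\Pi_S$ and $\zeta\in\Pi^S$, the function
$$\varphi(u)=\psi_\chi(u)^{-1}\lambda_{\fc,\chi}(u(\xi\otimes\zeta))$$
is continuous on the compact abelian group $N_\fb(k)N_\fc(\A)\backslash N_\fb(\A)$. Its Fourier coefficients are the numbers
$\lambda_{\fb,\chi'}(\xi\otimes\zeta)$, for $\chi'\in\cE(\fb,\fc,\chi)$. If they all vanish, then $\varphi(1)=0$, which gives one
inclusion. Conversely, let $\xi\in\cK(\lambda_{\fc,\chi})$. As $N_\fb(k)$ is dense in $N_{\fb,S}$, every class in $[N_\fb]$ has a
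representative $u$ such that $u_S$ fixes $\xi$. So $\varphi=0$, and all its Fourier coefficients vanish.

For a), apply b) along the chain of algebras $\fc+\fb^i$. It runs from $\fb$ down to $\fc$, and
$(\fc+\fb^i)^2\subset\fc+\fb^{i+1}$.

For c), let $B$ be a compact open subgroup of $N_{\fb,S}$, with Haar measure of volume $1$, and put
$$\xi'=\int_B\psi_\chi(u)^{-1}u\xi\,du.$$
Then $\xi'-\xi\in\Pi_S(\fb,\chi)$. For $\chi'\in\cE(\fb,\fc,\chi)$, the number $\lambda_{\fb,\chi'}(\xi'\otimes\zeta)$ equals
$\lambda_{\fb,\chi'}(\xi\otimes\zeta)$ if $\psi_{\chi'}=\psi_\chi$ on $B$, and $0$ otherwise. The group $N_{\fb,S}$ is an
increasing union of compact open subgroups. For $B$ large, the first case occurs only when $\chi'$ lies in the neighbourhood of
$\chi$ given by the hypothesis. Hence $\xi'\in\cK(\lambda_{\fb,\chi'})$ for every $\chi'$, and we conclude by b).
\end{proof}

Let $\cW$ be a nonzero Whittaker form on $\Pi$ for $\psi_{\theta_N}$, a product of local Whittaker forms. The two series
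$$U_H(w)=\sum_{\gamma\in N(k)\backslash P(k)}\cW(\gamma w),\qquad V_{ke_1}(w)=\sum_{\gamma\in N(k)\backslash Q(k)}\cW(\gamma w)$$
converge absolutely (\cite{CP1}, \cite[Lecture 5]{C}). By the Banach--Steinhaus theorem they define forms on $\Pi$. As the central
character is trivial on $k^*$, they are fixed by the stabilisers in $G(k)$ of $H$ and of $ke_1$ respectively. We can therefore
define a form $U_{H'}$ for every hyperplane $H'$ of $k^n$, and a form $V_{\ell'}$ for every line $\ell'$, by
$$U_{\gamma H}=\gamma U_H,\qquad V_{\gamma ke_1}=\gamma V_{ke_1}\qquad(\gamma\in G(k)).$$
We write $U=U_H$ and $D=U_H-V_\ell$. Integrating the first series one column at a time gives the usual identity
\begin{equation}\label{whit}
U_{\fn,\theta_N}=\cW.
\end{equation}

Replacing $\psi(x)$ by $\psi(ax)$ for a suitable $a\in k^*$, we assume that $\psi_v$ has conductor $\mathfrak{O}_v$ for $v\in S$.
Let $\xi^\circ\in\Pi_S$ be the product of the essential vectors of the $\Pi_v$, $v\in S$. It is fixed by
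$\prod_{v\in S}GL(n-1,\mathfrak{O}_v)$, and its Whittaker function is nonzero at $1$ (\cite{JPS3}, \cite{M2}). Thus
$\xi^\circ\notin\cK(\cW)$.

Until the end of this section we make the following assumption.
\begin{description}
\item[$(\ast)$] The function $L(s,\Pi\times\tau)$ is nice for every cuspidal representation $\tau$ of $GL(d,\A)$, with
$1\leq d\leq m$, which is unramified at the places of $S$.
\end{description}
It is used only through the inversion of the Rankin--Selberg integrals, due to Cogdell and Piatetski-Shapiro
(\cite{CP1}, \cite{CP2}; see \cite[Lecture 5]{C} for twists of any given rank). We quote their result in our notation.

\begin{prop}[Cogdell and Piatetski-Shapiro]\label{inversion}
Under $(\ast)$, one has $\xi^\circ\in\cK(D_\fy)$. In other words, for all $\zeta\in\Pi^S$ and $w=\xi^\circ\otimes\zeta$,
$$\int_{[N_\fy]}U_H(uw)\psi_\theta(u)^{-1}du=\int_{[N_\fy]}V_\ell(uw)\psi_\theta(u)^{-1}du.$$
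\end{prop}

In those references this is written $\mathbb{P}_mU_w(1)=\mathbb{P}_mV_w(1)$, where $V_w$ is the series attached to the stabiliser
of $e_{m+1}$. We recall the reason for it. Replace $w$ by $hw$, with $h\in GL(m,\A)$. Both sides become functions on
$GL(m,k)\backslash GL(m,\A)$, unramified at $S$ and rapidly decreasing on the fibres of $|\det|$. Their Mellin transforms against a
cusp form or a unitary Eisenstein series vanish unless that form is generic. In the generic case they unfold to the two
sides of the functional equation of \cite{JPS4}. By $(\ast)$, they continue to the same entire function, bounded in vertical
strips. Mellin inversion and Langlands' spectral decomposition then show that the two functions of $h$ are equal.

We now carry this identity from $\fy$ to $\fa_0$, keeping track of the fact that it does not read $0=0$.

\begin{prop}\label{move}
For every integer $c$ with $0\leq c\leq r$, there is a vector in $\cK(D_{\fa_c})$ which is not in $\cK(U_{\fa_c})$.
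\end{prop}
\begin{proof}
The proof is by descending induction on $c$. By (\ref{ar}), (\ref{whit}) and Proposition \ref{der} a), we have
$$\cK(D_\fy)\subset\cK(D_{\fa_r}),\qquad\cK(U_{\fa_r})\subset\cK(\cW).$$
So for $c=r$ we can take $\xi^\circ$, by Proposition \ref{inversion}.

Let $c<r$, let $\xi$ be a suitable vector for $c+1$, and put $\fe=\fa_c\cap\fa_{c+1}$. The elements $\gamma(\chi)$ of
Lemma \ref{exchange} fix both $U$ and $D$. For $\chi\in\cE(\fa_{c+1},\fe)$ near $\theta$, formula (\ref{transport}) gives
$$\xi=\gamma(\chi)_S\,\xi\in\cK(D_{\fa_{c+1},\chi}).$$
By Proposition \ref{der} c), there is $\xi'\in\cK(D_\fe)$ congruent to $\xi$ modulo $\Pi_S(\fa_{c+1},\theta)$. Because of this
congruence, $\xi'$ is not in $\cK(U_{\fa_{c+1}})$, hence not in $\cK(U_\fe)$.

Now apply Proposition \ref{der} b) to $\fe\subset\fa_c$. There is $\chi\in\cE(\fa_c,\fe)$ such that
$\xi'\notin\cK(U_{\fa_c,\chi})$, whereas $\xi'\in\cK(D_{\fa_c,\chi})$. Let $\gamma$ be the element attached to $\chi$ by
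Lemma \ref{exchange}, with $\fb=\fa_c$. By (\ref{transport}), the vector $\gamma_S^{-1}\xi'$ is suitable for $c$.
\end{proof}

The algebra $\fa_0$ does not distinguish between the hyperplanes $H_t$. We can thus compare two of the forms $U_{H_t}$ with the same
form $V_\ell$, and then climb back through the derivatives attached to the $\fu_j$.

\begin{prop}\label{two}
There are a hyperplane $H'\neq H$ and a vector $\xi\in\Pi_S$ such that $U_H$ and $U_{H'}$ have the same restriction to
$\xi\otimes\Pi^S$, and this restriction is nonzero.
\end{prop}
\begin{proof}
Choose $\xi_r\in\cK(D_{\fa_0})$ outside $\cK(U_{\fa_0})$, by Proposition \ref{move}. For $(f',t)$ near $(f,0)$, the element $\gamma$
of Lemma \ref{open} normalises $\fa_0$, and $\gamma_S$ fixes $\xi_r$. Hence, by (\ref{transport}),
$$\xi_r\in\cK\big((U_{H_t}-V_\ell)_{\fa_0,\theta_{f'}}\big).$$
Fix $t\neq0$ near $0$, and put $H'=H_t$ and $\Delta=U_H-U_{H'}$. Subtracting the relations for $0$ and for $t$ eliminates
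$V_\ell$. We obtain
\begin{equation}\label{near}
\xi_r\in\cK(\Delta_{\fa_0,\theta_{f'}})\quad\text{for all $f'$ of degree $-1$ near $f$}.
\end{equation}

Starting from $\xi_r$, we construct vectors $\xi_j\in\cK(\Delta_{\fu_j})$ for $j=r-1,\dots,0$, all congruent to $\xi_r$ modulo
$\Pi_S(\fa_0,\theta)$. Suppose that $\xi_j$ is given, with $j\geq1$. We claim that $\xi_j\in\cK(\Delta_{\fu_j,\chi})$ for all
$\chi\in\cE(\fu_j,\fu_{j-1})$ near $\theta$. For $j=r$, this follows from (\ref{near}) and the description of $\cE(\fu_r,\fu_{r-1})$ given before
Lemma \ref{column}. For $j<r$, it follows from that lemma and (\ref{transport}), because $\gamma(\chi)$ fixes $\Delta$ and
$\gamma(\chi)_S$ fixes $\xi_j$. Proposition \ref{der} c) now provides $\xi_{j-1}$, since
$\Pi_S(\fu_j,\theta)\subset\Pi_S(\fa_0,\theta)$.

As $\fu_0=0$, the vector $\xi=\xi_0$ lies in $\cK(\Delta)$. Being congruent to $\xi_r$, it is not in $\cK(U_{\fa_0})$. By
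Proposition \ref{der} a), it is not in $\cK(U)$.
\end{proof}

One extra hyperplane is enough to produce an automorphic form.

\begin{thm}\label{conv}
Let $n\geq3$, let $\Pi\in\cU(n,k)$, and let $S$ be a nonempty finite set of finite places. Suppose that $L(s,\Pi\times\tau)$ is nice
for all cuspidal $\tau$ of rank at most $n/2$ which are unramified at $S$. Then there is an automorphic representation $\Pi'$ of
$GL(n,\A)$ with $\Pi'_v\simeq\Pi_v$ for all $v\notin S$.
\end{thm}
\begin{proof}
Take $H'$ and $\xi$ as in Proposition \ref{two}. Let $\Lambda$ be the nonzero form on $\Pi^S$ given by
$$\Lambda(\zeta)=U_H(\xi\otimes\zeta)=U_{H'}(\xi\otimes\zeta).$$
Choose a basis $x_1,\dots,x_n$ of the dual of $k^n$ such that $H=\ker x_1$ and $H'=\ker x_2$. A hyperplane $H''$ near $H'$ is the kernel
of a unique form $x''=x_2+\sum_{i\neq2}t_ix_i$. Let $p\in G(k)$ carry $x_2$ to $x''$ and fix the other $x_i$. Then $pH=H$ and
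$pH'=H''$, and $p_S$ fixes $\xi$ if $H''$ is near enough to $H'$. So $\xi$ lies in the kernel at $S$ of
$U_H-U_{H''}=p(U_H-U_{H'})$.

It follows that there is a compact open subgroup $J$ of $G_S$, fixing $\xi$, with the following property. For every $\gamma\in G(k)$
with $\gamma_S\in J$, the forms $\gamma U_{H'}=U_{\gamma H'}$ and $U_H$ agree on $\xi\otimes\Pi^S$. This means that
$\Lambda((\gamma^S)^{-1}\zeta)=\Lambda(\zeta)$ for all such $\gamma$ and all $\zeta$.

As $G(k)$ is dense in $G_S$, we have $G(\A)=G(k)JG^S$. By the invariance just proved, the formula
$$\varphi_\zeta(\gamma jg)=\Lambda(g\zeta)\qquad(\gamma\in G(k),\ j\in J,\ g\in G^S)$$
defines a smooth function on $G(k)\backslash G(\A)/J$. The map $\zeta\mapsto\varphi_\zeta$ is $G^S$-equivariant and nonzero. Choose
$\zeta$ finite under the maximal compact subgroup at infinity, with $\varphi_\zeta\neq0$. Then $\varphi_\zeta$ is finite under this
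subgroup and under the centre of the enveloping algebra. It has moderate growth in the archimedean variable, because $\Lambda$ is
continuous on a representation of moderate growth. So $\varphi_\zeta$ is an automorphic form in the sense of \cite{BJ}.

The module it generates under the global Hecke algebra is cyclic, and therefore has an irreducible quotient $\Pi'$. This is an
automorphic representation. The resulting map from $\Pi^S$ to $\Pi'$ is nonzero, so $\Pi'_v\simeq\Pi_v$ for $v\notin S$.
\end{proof}

\section{Cubic extensions and automorphic lifts}

We use the local Langlands correspondence for general linear groups (\cite{HT}, \cite{He1}, and \cite{L2} at archimedean places).
It respects contragredients, central characters, and the $L$ and $\epsilon$ factors of pairs. By \cite{Tad} and \cite{V}, the unitary
generic representations are those with a parameter of the form
$$\phi_0\oplus\bigoplus_i\big(\phi_i|\ |^{x_i}\oplus\phi_i|\ |^{-x_i}\big),\qquad0<x_i<1/2,$$
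where all the $\phi_i$ are tempered. This class of parameters is stable under direct sums, and under restriction and induction
along finite extensions.

Let $E/F$ be a finite extension of number fields, $\pi\in\cU(n,F)$ and $\tau\in\cU(d,E)$. Denote their local parameters by
$\phi(\pi_v)$ and $\phi(\tau_w)$. We define representations $\BC(\pi)$ and $\AI(\tau)$ place by place, by
$$\phi(\BC(\pi)_w)=\phi(\pi_v)_{|E_w}\quad(w|v),\qquad\phi(\AI(\tau)_v)=\bigoplus_{w|v}\Ind_{E_w}^{F_v}\phi(\tau_w).$$
Their central characters are $\omega_\pi\circ N_{E/F}$ and $\delta^d\,{\omega_\tau}_{|\A_F^*}$, where $\delta$ is the determinant of the
permutation representation attached to $E/F$. Hence $\BC(\pi)\in\cU(n,E)$ and $\AI(\tau)\in\cU(d[E:F],F)$. Both operations commute
with contragredients. The problem is to show that they preserve automorphy.

\begin{LM}\label{adj}
One has $L(s,\BC(\pi)\times\tau)=L(s,\pi\times\AI(\tau))$, and likewise for the global $\epsilon$ factors. The equality of
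$L$-functions remains true after removing the factors at a finite set of places of $F$ and at the places above them.
\end{LM}
\begin{proof}
At each place $v$ we have
$$\phi(\pi_v)\otimes\phi(\AI(\tau)_v)\simeq\bigoplus_{w|v}\Ind_{E_w}^{F_v}\big(\phi(\BC(\pi)_w)\otimes\phi(\tau_w)\big).$$
Local $L$-factors are inductive. Local $\epsilon$ factors, taken with $\psi_v$ and $\psi_v\circ\tr_{E_w/F_v}$, are inductive up to the
$nd$-th power of Langlands' constant $\lambda(E_w/F_v,\psi_v)$. The product of these constants over all $w$ is $1$ (see \cite{Ta}).
\end{proof}

Let $\sigma_1,\dots,\sigma_t$ be unitary cuspidal representations of general linear groups over a number field $k$. The
representation parabolically induced from their tensor product is irreducible (\cite{Be}, \cite{Ba}) and automorphic \cite{L1}. We
denote it by $\sigma_1\boxplus\dots\boxplus\sigma_t$, and call the $\sigma_i$ its constituents. Its local parameters are the direct sums
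of those of the $\sigma_i$. Let $\cA(n,k)\subset\cU(n,k)$ be the set of such representations of $GL(n,\A_k)$. We recall three
standard facts. In them $\sigma$ and $\sigma'$ are unitary cuspidal, and $L^T$ is the partial $L$-function outside a large finite set
of places $T$.

\begin{itemize}
\item[(F1)] The function $L(s,\sigma\times\sigma')$ is nice unless $\sigma'\simeq\widetilde\sigma\otimes|\det|^{iy}$ for some real $y$
(\cite{JPS4}, \cite{CP3}, \cite{GS}).

\item[(F2)] The function $L^T(s,\sigma\times\sigma')$ is holomorphic and nonzero for $\mathrm{Re}(s)>1$. At $s=1$ it has a simple pole
if $\sigma'\simeq\widetilde\sigma$, and a finite nonzero value otherwise (\cite{JS}, \cite{Sh}).

\item[(F3)] Every automorphic representation is a subquotient of a representation induced from cuspidal ones \cite{L1}. Two elements
of $\cA(n,k)$ which agree at almost all places are isomorphic \cite{JS}.
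\end{itemize}

We first remove the exceptional set $S$ from the conclusion of Theorem \ref{conv}.

\begin{prop}\label{criterion}
Let $n\geq3$ and $\Pi\in\cU(n,k)$. Assume the following.
\begin{description}
\item i) For every unitary cuspidal $\tau$ of rank at most $n/2$, the functions $L^T(s,\Pi\times\tau)$ and
$L^T(s,\widetilde\Pi\times\tau)$ extend holomorphically to $\mathrm{Re}(s)>1$ when $T$ is large.
\item ii) There are disjoint nonempty finite sets $S_1$, $S_2$ of finite places, and unitary id\`ele class characters $\eta_1$, $\eta_2$,
with this property: for $j=1,2$, the function $L(s,\Pi\times(\tau\otimes\eta_j))$ is nice for every unitary cuspidal $\tau$ of rank at
most $n/2$ which is unramified at $S_j$.
\end{description}
Then $\Pi\in\cA(n,k)$.
\end{prop}
\begin{proof}
Twisting $\tau$ by a power of $|\det|$ only translates $s$, so Theorem \ref{conv} applies to $\Pi\otimes\eta_j$. After untwisting, we
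get an automorphic representation $\Pi_j$ which agrees with $\Pi$ outside $S_j$. By (F3), it is a subquotient of the representation
induced from
$$\sigma_1|\det|^{s_1}\otimes\dots\otimes\sigma_t|\det|^{s_t},$$
where $\sigma_i$ is unitary cuspidal of rank $n_i$ and the $s_i$ are real. The central character of $\Pi$ is unitary, so
$\sum_in_is_i=0$.

Suppose that the $s_i$ are not all zero. Then the smallest is negative and the largest is positive, and one of the two corresponding
ranks is at most $n/2$. Passing to contragredients if necessary, and renumbering, we may assume that $s_1<0$ is the smallest and that
$n_1\leq n/2$. By (F2), the product
$$L^T(s,\Pi\times\widetilde\sigma_1)=\prod_iL^T(s+s_i,\sigma_i\times\widetilde\sigma_1)$$
has a pole at $s=1-s_1>1$, since its first factor has a pole there and no factor vanishes. This contradicts i).

So all the $s_i$ are zero. The induced representation is then irreducible, and $\Pi_j\in\cA(n,k)$. By (F3), we have
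$\Pi_1\simeq\Pi_2$. As every place lies outside $S_1$ or outside $S_2$, this representation is isomorphic to $\Pi$.
\end{proof}

From now on $E/F$ is a cubic extension. We consider the two statements
$$(B_n):\quad\BC(\pi)\in\cA(n,E)\ \text{ for all }\pi\in\cA(n,F),$$
$$(I_d):\quad\AI(\tau)\in\cA(3d,F)\ \text{ for all }\tau\in\cA(d,E).$$

\begin{prop}\label{alternate}
a) Let $n\geq3$. If $(I_d)$ holds for all $d\leq n/2$, then $(B_n)$ holds.\\
b) Let $d\geq1$. If $(B_n)$ holds for all $n\leq3d/2$, then $(I_d)$ holds.
\end{prop}
\begin{proof}
a) Let $\pi\in\cA(n,F)$. We check the hypotheses of Proposition \ref{criterion} for $\Pi=\BC(\pi)$. If $\tau$ is unitary cuspidal over
$E$, of rank $d\leq n/2$, then $\AI(\tau)\in\cA(3d,F)$. By Lemma \ref{adj},
\begin{equation}\label{product}
L(s,\Pi\times\tau)=\prod_{\sigma,\sigma'}L(s,\sigma\times\sigma'),
\end{equation}
where $\sigma$ runs over the constituents of $\pi$, and $\sigma'$ over those of $\AI(\tau)$. The same factorisation holds for partial
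$L$-functions, for $\epsilon$ factors, and for contragredients. Thus i) follows from (F2).

Let $v$ be a finite place of $F$ which splits completely in $E$, and at which $\pi$ is unramified. Let $S$ be the set of the three
places above $v$. The group $\prod_{w\in S}\mathfrak{O}_w^*$ is a compact subgroup of the id\`ele class group of $E$. Hence there is a
unitary id\`ele class character $\eta$ which is ramified at each place of $S$. If $\tau$ is unramified at $S$, then the parameter of
$\AI(\tau\otimes\eta)$ at $v$ is a sum of ramified characters. So every constituent $\sigma'$ of $\AI(\tau\otimes\eta)$ is ramified at
$v$, while every constituent $\sigma$ of $\pi$ is unramified at $v$. By (F1) and (\ref{product}), the function
$L(s,\Pi\times(\tau\otimes\eta))$ is nice. There are infinitely many choices of $v$, and any two of them give ii).

b) Let $\tau\in\cA(d,E)$ and $\Pi=\AI(\tau)$, which has rank $3d\geq3$. If $\pi$ is unitary cuspidal over $F$, of rank $n\leq3d/2$,
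then $\BC(\pi)\in\cA(n,E)$. By Lemma \ref{adj}, the function $L(s,\Pi\times\pi)$ is the product of the $L(s,\sigma\times\sigma')$, where
$\sigma$ runs over the constituents of $\tau$, and $\sigma'$ over those of $\BC(\pi)$. As before, this gives i).

Let $v$ be a finite place of $F$ which splits completely in $E$, and above which $\tau$ is unramified. Let $\eta$ be a unitary id\`ele
class character of $F$ ramified at $v$. If $\pi$ is unramified at $v$, then the parameter of $\BC(\pi\otimes\eta)$ at any $w|v$ is a sum
of ramified characters. So all its constituents are ramified at $w$, and $L(s,\Pi\times(\pi\otimes\eta))$ is nice by (F1). Two choices of $v$
give ii), and Proposition \ref{criterion} applies.
\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $E/F$ be a cubic extension of number fields, Galois or not, and let $n\geq1$.
\begin{description}
\item i) Let $\pi$ be a unitary cuspidal representation of $GL(n,\A_F)$. There is an automorphic representation $\BC(\pi)$ of
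$GL(n,\A_E)$ whose parameter at every place $w$ is the restriction of the parameter of $\pi_v$, where $w|v$.
\item ii) Let $\tau$ be a unitary cuspidal representation of $GL(n,\A_E)$. There is an automorphic representation $\AI(\tau)$ of
$GL(3n,\A_F)$ whose parameter at every place $v$ is $\bigoplus_{w|v}\Ind_{E_w}^{F_v}\phi(\tau_w)$.
\end{description}
Both are isobaric sums of unitary cuspidal representations. More generally, $(B_n)$ and $(I_n)$ hold for all $n$.
\end{thm}
\begin{proof}
The statement $(B_1)$ is clear, as $\BC(\chi)=\chi\circ N_{E/F}$. By Proposition \ref{alternate} it implies $(I_1)$, which implies
$(B_3)$.

To prove $(B_2)$, let $\pi\in\cA(2,F)$, and apply $(B_3)$ to $\pi\boxplus\mathbf{1}$. The partial standard $L$-function of
$\BC(\pi\boxplus\mathbf{1})\in\cA(3,E)$ is
$$\zeta_E^T(s)\,L^T(s,\pi\times\AI(\mathbf{1})).$$
By $(I_1)$ and (F2), it has a pole at $s=1$. So the trivial character is a constituent of $\BC(\pi\boxplus\mathbf{1})$. The sum of the
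other constituents has the same local parameters as $\BC(\pi)$, whence $\BC(\pi)\in\cA(2,E)$.

Now let $n\geq4$, and assume $(B_{n'})$ for all $n'<n$. For $d\leq n/2$ we have $3d/2\leq3n/4<n$, so $(I_d)$ holds by
Proposition \ref{alternate} b). Then $(B_n)$ holds by Proposition \ref{alternate} a). This proves $(B_n)$ for all $n$, and $(I_d)$
follows for all $d$ by Proposition \ref{alternate} b).
\end{proof}

\begin{rem}
Both lifts commute with twisting by $|\det|^s$, so unitarity is no restriction on the cuspidal representation. By Lemma \ref{adj} and
(F2), for unitary cuspidal $\pi$ and $\tau$, the multiplicity of $\tau$ in $\BC(\pi)$ equals the multiplicity of $\pi$ in $\AI(\tau)$.
\end{rem}

\begin{rem}
For an extension of degree $e$, the argument reduces $(B_n)$ to the statements $(B_{n'})$ with $n'\leq en/4$. It therefore stops at
$e=4$. We claim nothing for non-normal extensions of degree at least $4$ without intermediate fields.
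\end{rem}

For cyclic extensions of prime degree, the operations $\BC$ and $\AI$ preserve the sets $\cA$ by \cite[Chapter 3]{AC}; see
\cite{HT} and \cite{He2} for the compatibility at all places. Restriction and induction being transitive, we obtain the following.

\begin{cor}\label{towers}
Let $M/F$ be a tower of extensions, each of which is cyclic or cubic. Then base change and automorphic induction along $M/F$ exist in
every rank, and agree with the local Langlands correspondence at all places. This applies in particular to $M=F(\alpha)$ when
$\alpha^{2^i3^j}\in F$.
\end{cor}

The next corollary extends the theorem of Arthur and Clozel on nilpotent groups \cite[Chapter 3]{AC}.

\begin{cor}\label{artin}
Let $\rho$ be an irreducible Artin representation of a number field $F$, with image $\Gamma$. Suppose that every chief factor of
$\Gamma$ is central or of order $3$. Then there is a cuspidal representation whose parameter at each place is the restriction of $\rho$. This
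holds in particular if $\Gamma$ is supersolvable of order $2^i3^j$, and if $\Gamma$ is any group of order $2\cdot3^j$.
\end{cor}
\begin{proof}
Let $1=\Gamma_0\subset\dots\subset\Gamma_t=\Gamma$ be a chief series. The group $\Gamma$ is supersolvable, so $\rho$ is induced from a
character $\chi$ of a subgroup $\Gamma'$. If $\Gamma_i/\Gamma_{i-1}$ is central, then $\Gamma'\Gamma_{i-1}$ is normal in
$\Gamma'\Gamma_i$, with cyclic quotient. Otherwise its index in $\Gamma'\Gamma_i$ divides $3$. So Corollary \ref{towers} applies to the
fixed field of $\Gamma'$, and $\AI(\chi)\in\cA(\dim\rho,F)$ has the local parameters of $\rho$. As $\rho$ is irreducible,
$L^T(s,\rho\otimes\widetilde\rho)$ has a simple pole at $s=1$. By (F2), $\AI(\chi)$ is cuspidal.

For the last assertion, note that a chief factor of order $2$ is central. A group of order $2\cdot3^j$ has a normal Sylow
$3$-subgroup, which acts trivially on the chief factors inside it. These factors are then irreducible representations over $\mathbb{F}_3$ of
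a group of order $2$, so they have order $3$.
\end{proof}

Finally, Tunnell's descent argument \cite{Tu} becomes available in every rank. We indicate by a subscript the field to which a base
change is made.

\begin{cor}\label{descent}
Let $E/F$ be a non-normal cubic extension, $M$ its Galois closure, and $K$ the quadratic subextension of $M/F$. Let $\Pi\in\cU(n,F)$.
Suppose that $\BC_K(\Pi)\in\cA(n,K)$, that $\BC_E(\Pi)\in\cA(n,E)$, and that $\BC_M(\Pi)$ is cuspidal. Then $\Pi$ agrees at almost all
places with a cuspidal representation of $GL(n,\A_F)$.
\end{cor}
\begin{proof}
The representation $\BC_K(\Pi)$ is cuspidal, since its base change to $M$ is cuspidal. It is Galois invariant, so by \cite{AC} it equals
$\BC_K(\pi)$ for some unitary cuspidal $\pi$. By Theorem \ref{main}, $\BC_E(\pi)\in\cA(n,E)$. Now $\BC_E(\pi)$ and $\BC_E(\Pi)$ have the
same cuspidal base change to $M$. By \cite{AC} again, they differ at most by the quadratic character of $M/E$, which is the base change of
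that of $K/F$. After twisting $\pi$ by the latter if necessary, we have both $\BC_K(\pi)\simeq\BC_K(\Pi)$ and
$\BC_E(\pi)\simeq\BC_E(\Pi)$. A finite place $v$ of $F$ which is unramified in $M$ lies below a place of degree one of $K$ or of $E$.
Hence $\pi_v\simeq\Pi_v$ at every such place.
\end{proof}

\end{document}
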